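\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\ot}{\otimes}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\hq}{\hat q}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title[On strictly outer actions of quantum groups]
{On strictly outer actions of quantum groups\\ on the hyperfinite II$_1$ factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

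\begin{abstract}\noindent
A locally compact quantum group and its dual both act on the bounded operators of the regular representation.
We call the quantum group doubly amenable when the two actions share almost invariant Hilbert--Schmidt operators.
We show that a doubly amenable quantum group with trivial scaling group has exactly one strictly outer action on the hyperfinite II$_1$ factor, up to cocycle conjugacy.
Amenability of the quantum group and of its dual does not suffice: a Kac algebra built from $\mathrm{PGL}_2(\mathbb Q)$ has both properties and two inequivalent actions.
\end{abstract}
\maketitle

\section*{Introduction and main results}

Let $R$ be the hyperfinite II$_1$ factor.
After work of Connes and Jones, Ocneanu proved that a countable amenable group has a single outer action on $R$ up to cocycle conjugacy \cite{Oc85}.
Jones showed that this fails for every non-amenable countable group \cite{Jo83}.
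The counterpart for inclusions of finite index is Popa's classification of amenable subfactors \cite{Po94}.

Irreducible regular inclusions of depth two and arbitrary index are governed by strictly outer actions of locally compact quantum groups \cite{EN96,Va01}.
Which quantum groups act in this way on $R$, and when is the action unique?
Vaes raised the existence question for injective factors \cite{Va05}.
He proved that an action on $R$ forces coamenability and a trivial scaling group.
He constructed actions on $R$ for groups, for coamenable compact Kac algebras and for certain discrete Kac algebras, and actions on injective factors for coamenable bicrossed products.
Uniqueness was proved by Masuda and Tomatsu for amenable discrete Kac algebras and their compact duals \cite{MT07}.
Among non-discrete non-compact groups, it was recently obtained by Nishihara for amenable groups with a compact open subgroup \cite{Ni26}, and by Houdayer and Marrakchi for $\mathbb R$ \cite{HM26}.
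We know of no earlier result for general locally compact quantum groups.

Our setting has a parallel in Brothier's study of fixed point planar algebras \cite{Br16}.
He places the product of a factor and its opposite inside a matrix algebra indexed by the vertices of a graph, and shows that its relative commutant is the algebra of functions on the vertices.
Using functions on the vertices, he then transfers amenability from the symmetry group to the subfactor.
For a quantum group, a similar commutant relation, \eqref{eq:outer} below, lets the factor and its opposite detect the variable over which we average.
The relevant amenability turns out to be a joint property of the quantum group and its dual.

Let $\G$ have trivial scaling group.
The comultiplications of $\G$ and of its dual $\hat\G$ extend to actions on $B(L^2(\G))$.
We say that $\G$ is \emph{doubly amenable} if one sequence of Hilbert--Schmidt operators is almost invariant under both, see Definition \ref{def:da}.

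\begin{letterthm}\label{theo:A}
Let $\G$ be a second countable locally compact quantum group with trivial scaling group.
If $\G$ is doubly amenable, then it has a strictly outer action on $R$, and any two such actions are cocycle conjugate.
\end{letterthm}

The hypothesis is self-dual.
It holds for amenable discrete Kac algebras and for amenable locally compact groups, hence for their duals.
So the uniqueness assertion of \cite[Conjecture H]{HM26} is the commutative case, and the cocommutative case is a uniqueness theorem for coactions.
One might expect that it is enough for $\G$ and $\hat\G$ to be amenable.
An infinite index version of the Bisch--Haagerup construction \cite{BH96} shows otherwise.

\begin{letterthm}\label{theo:B}
Let $G=G_1G_2$ be a countable group, where $G_1,G_2$ are amenable subgroups with trivial intersection, and let $\G$ be their bicrossed product.
Then $\G$ and $\hat\G$ are amenable and coamenable, and $\G$ acts strictly outerly on $R$.
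This action is unique up to cocycle conjugacy if and only if $G$ is amenable, if and only if $\G$ is doubly amenable.
In particular, uniqueness fails for a bicrossed product with $G=\mathrm{PGL}_2(\mathbb Q)$.
\end{letterthm}

We do not know whether uniqueness implies double amenability for every $\G$.

Actions of a quantum group have no tensor product, so we do not split off a model action.
Instead we average a density over a F\o lner projection, take its square root, and deduce that an asymptotic fixed point algebra is a factor.
Several tools are classical.
Lemma \ref{lem:markov} is a form of Connes' level set trick \cite{Co76}, the passage from tuples to single operators goes back to Haagerup \cite{Ha85}, and the final intertwining is the usual one, as in \cite[Section 2]{SW}.
The existence proof combines infinite tensor product actions, as in \cite{Va05}, with the Kaimanovich--Vershik construction of Liouville measures \cite{KaV83}.

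\section{Preliminaries and a F\o lner condition}

\subsection{Quantum groups and their actions}

All von Neumann algebras have separable predual, and $\ot$ is their tensor product.
We follow \cite{KV03}.
Thus $\G=(A,\Delta)$, the algebra $A$ acts standardly on $H$, and the multiplicative unitary $W\in A\ot\hat A$ satisfies
$$\Delta(a)=W^*(1\ot a)W,\qquad(\id\ot\hat\Delta)W=W_{13}W_{12}.$$
The multiplicative unitary of $\hat\G$ is $\hat W=\Sigma W^*\Sigma$, where $\Sigma$ is the flip.
A corepresentation is a unitary $U\in A\ot B(K)$ with $(\Delta\ot\id)U=U_{13}U_{23}$.
By \cite{BDS13}, an isometry or co-isometry satisfying this identity is automatically unitary.

An action on $P$ is a unital normal embedding $\gamma:P\to A\ot P$ with $(\Delta\ot\id)\gamma=(\id\ot\gamma)\gamma$.
A cocycle is a unitary $w\in A\ot P$ with
\begin{equation}\label{eq:cocycle}
(\Delta\ot\id)w=w_{23}(\id\ot\gamma)(w).
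\end{equation}
Then $\Ad w\circ\gamma$ is again an action.
A cocycle embedding of $(M,\alpha)$ in $(P,\gamma)$ is a unital normal embedding $\phi$ together with a cocycle $w$ such that
\begin{equation}\label{eq:morphism}
w\gamma(\phi(x))w^*=(\id\ot\phi)\alpha(x)\quad\text{for }x\in M.
\end{equation}
It is a cocycle conjugacy if $\phi$ is onto.

An action on a factor $P$ is strictly outer if $\gamma(P)$ has trivial relative commutant in the crossed product.
By \cite[Proposition 2.7]{Va05}, this is equivalent to
\begin{equation}\label{eq:outer}
\gamma(P)'\cap(B(H)\ot P)=A'\ot1.
\end{equation}
This property survives cocycle perturbations and tensor products with trivial actions on factors.
By \cite[Theorem 3.5 and its proof]{Va05}, a strictly outer action on a II$_1$ factor preserves the trace, and it can exist only if the scaling group is trivial.
Here $\gamma$ preserves a trace $\Tr$ if $(\id\ot\Tr)\gamma(x)=\Tr(x)1$ for $x\geq0$.

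From now on the scaling group is trivial.
The antipode $S$ is then an involutive normal $*$-anti-automorphism with $\Delta S=(S\ot S)\Delta^\op$, and $(S\ot\id)U=U^*$ for every corepresentation.
Applying $S$ to the relation $U^*U=1$ gives $\sum_jU_{ij}^*U_{kj}=\delta_{ik}$.
This has two consequences.
If $\gamma$ is trace preserving, so is the action $\Ad U^*\circ(\id\ot\gamma)$ on $B(K)\ot P$.
And for a normal state $\nu$ on $B(K)$, the map
\begin{equation}\label{eq:TU}
T^U_\nu(a)=(\id\ot\nu)\big(U(a\ot1)U^*\big)
\end{equation}
preserves the trace of $B(H)$.

A trace preserving action is implemented on $L^2(P)$ by the corepresentation given by $U^*(\eta\ot x)=\gamma(x)(\eta\ot1)$, see \cite{Va01}.
For a normal state $\mu$ on $A$ we put $T_\mu=(\mu\ot\id)\gamma$.
On $L^2(P)$ this map equals $(\mu\ot\id)(U^*)$, so its adjoint is $T_{\mu\circ S}$.

\subsection{Almost invariant elements}

A Markov map on $(P,\Tr)$ is a normal unital completely positive map $T$ that preserves the trace.
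Its energy is $\cE(x)=2\|x\|_2^2-2\operatorname{Re}\langle Tx,x\rangle$.
Note that $\cE(x^*)=\cE(x)$.

\begin{lem}\label{lem:markov}
Let $\cE$ be the energy of a Markov map and let $x\in L^2(P)$.
\begin{enumerate}
\item If $x=x^*$ and $h$ is real, $1$-Lipschitz and vanishes at $0$, then $\cE(h(x))\leq\cE(x)$.
\item If $\cE(x)<\ep^2\|x\|_2^2$, there is a non-zero finite projection $p$ with $\cE(p)\leq2\ep\Tr(p)$.
\end{enumerate}
\end{lem}

\begin{proof}
By approximation, we only consider self-adjoint elements $x=\sum s_ie_i$ with finite spectrum, where $\sum e_i=1$.
We have $\cE(x)=\sum_{i\neq j}(s_i-s_j)^2\Tr(T(e_i)e_j)$, which gives (1).
For (2), passing to the real or imaginary part and then to the absolute value, we may assume $x\geq0$.
Put $p_t=1_{(t,\infty)}(x^2)$.
Then $\int_0^\infty\Tr(p_t)dt=\|x\|_2^2$, while
$$\int_0^\infty\cE(p_t)dt=\sum_{i\neq j}|s_i^2-s_j^2|\Tr(T(e_i)e_j)\leq2\|x\|_2\cE(x)^{1/2}.\qedhere$$
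\end{proof}

For $X\in A\ot P$ write $\|X\|_\mu^2=(\mu\ot\Tr)(X^*X)$, so that $\|YX(1\ot y)\|_\mu\leq\|Y\|\|X\|_\mu\|y\|$.
The energy of $T_\mu$ is
$$\cE_\mu(x)=\|\gamma(x)-1\ot x\|_\mu^2,$$
and it obeys the Leibniz rule $\cE_\mu(xy)^{1/2}\leq\|x\|\cE_\mu(y)^{1/2}+\|y\|\cE_\mu(x)^{1/2}$.
A bounded sequence in $L^2(P)$ is \emph{almost invariant} if $\cE_\mu(x_n)\to0$ for every $\mu$.
It suffices to test one faithful $\mu$, because the normal states dominated by its multiples are norm dense.

We also use the Powers--St\o rmer inequality $\|a^{1/2}-b^{1/2}\|_2^2\leq\|a-b\|_1$.

\subsection{Double amenability}

The formulas $\delta(a)=W^*(1\ot a)W$ and $\hat\delta(a)=\hat W^*(1\ot a)\hat W$ define trace preserving actions of $\G$ and $\hat\G$ on $B(H)$.
They extend $\Delta$ and $\hat\Delta$, and $(\nu\ot\id)\hat\delta=T^W_\nu$.

\begin{defi}\label{def:da}
We say that $\G$ is \emph{doubly amenable} if some sequence of unit vectors in $\HS(H)=L^2(B(H))$ is almost invariant for both $\delta$ and $\hat\delta$.
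\end{defi}

Together, $\delta$ and $\hat\delta$ form an action of the Drinfeld double, which explains the name.
For a non-zero finite rank projection $q$ on $H$, put $\hq=q/\|q\|_2$ and $\omega_q=\Tr(\hq^2\,\cdot\,)$.
Apply Lemma \ref{lem:markov}(2) to $\frac12(T_\mu+T^W_\nu)$, with $\mu$ and $\nu$ faithful.
We see that the unit vectors in the definition may be taken of the form $\hq_n$.
We then call $(q_n)$ a \emph{F\o lner sequence}.

\begin{lem}\label{lem:folner}
Let $(q_n)$ be a F\o lner sequence.
\begin{enumerate}
\item If $\alpha$ is a trace preserving action on a finite factor $M$ and $u\in M$ is a unitary, then $\|[\alpha(u),\hq_n\ot1]\|_2\to0$ in $L^2(B(H)\ot M)$.
\item For a normal state $\nu$ on $\hat A$, we have $\|\nu*\omega_{q_n}-\omega_{q_n}\|\to0$ in $\hat A_*$, where $\nu*\nu'=(\nu\ot\nu')\hat\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Proof of (1).
Let $U$ implement $\alpha$, and let $T=T^U_\theta$, where $\theta$ is the vector state of $u\in L^2(M)$.
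The commutator sends $\eta\ot1$ to $[U^*,\hq_n\ot1](\eta\ot u)$.
Its squared norm is therefore the energy of $\hq_n$ for $T$.
Fix a normal state $\nu$ on $B(H)$.
The identity $W_{12}U_{13}=U_{23}W_{12}U_{23}^*$ shows that $T^W_\nu T=T^W_{\nu'}$ for a normal state $\nu'$.
Hence $\langle T\hq_n,(T^W_\nu)^*\hq_n\rangle\to1$.
A contraction and its adjoint have the same almost fixed vectors, so $\langle T\hq_n,\hq_n\rangle\to1$.

Proof of (2).
We have $\omega_q(a)=(\nu\ot\Tr)\hat\delta(\hq a\hq)$ and $(\nu*\omega_q)(a)=(\nu\ot\Tr)((1\ot\hq)\hat\delta(a)(1\ot\hq))$.
These differ by at most $2\|a\|\|\hat\delta(\hq)-1\ot\hq\|_\nu$.
\end{proof}

\section{Construction of almost invariant elements}

\subsection{Averages and their square roots}

Let $\gamma$ be a trace preserving action on $(P,\Tr)$ and let $q$ be a non-zero finite rank projection on $H$.
Put $\Lambda_q=T_{\omega_q\circ S}$.
If $\rho\in P_+$ has finite trace, then
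\begin{equation}\label{eq:dual}
\Tr(\Lambda_q(\rho)z)=\Tr\big((\hq^2\ot\rho)\gamma(z)\big)\quad\text{for }z\in P.
\end{equation}
In other words, $\Lambda_q(\rho)=\gamma_*(\hq^2\ot\rho)$, where $\gamma_*:L^1(B(H)\ot P)\to L^1(P)$ is the predual of $\gamma$.
This is a contraction, and $\gamma_*(\gamma(a)X\gamma(b))=a\gamma_*(X)b$.

\begin{lem}\label{lem:root}
Put $\xi=\Lambda_q(\rho)^{1/2}$ and $\sigma=\hq\ot\rho^{1/2}$.
\begin{enumerate}
\item We have $\cE_\mu(\xi)\leq2\Tr(\rho)\cE_\mu(\hq)$, where the last energy refers to $\delta$.
\item For a unitary $u\in P$, we have $\|[u,\xi]\|_2^2\leq2\|\sigma\|_2\|[\gamma(u),\sigma]\|_2$.
\item For a contraction $a\in P$, we have
$$\|a\Lambda_q(\rho)a^*-\Lambda_q(a\rho a^*)\|_1\leq2\|\sigma\|_2\|(\gamma(a)-1\ot a)\sigma\|_2.$$
\end{enumerate}
\end{lem}

\begin{proof}
Proof of (1).
Let $V$ be the corepresentation on $K=\HS(H)=H\ot\bar H$ that implements $\delta$.
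Let $t(a)$ be right multiplication by $a$ on $K$, and put $\pi=t\circ S$, a normal representation of $A$.
In matrix coefficients one reads $V=V'W$, where $W$ acts on the leg $H$ and $V'=(S\ot t)(W)$ acts on the leg $\bar H$.
Apply the anti-isomorphism $S\ot t$ to the formula $W^*(1\ot S(a))W=\Delta(S(a))$.
This gives
\begin{equation}\label{eq:cov}
V(1\ot\pi(a))V^*=(\id\ot\pi)\Delta^\op(a).
\end{equation}

Consider the trace preserving action $\tilde\gamma=\Ad(V\oplus1)^*\circ(\id\ot\gamma)$ on $B(K\oplus\C)\ot P$.
Put $Y=(\pi\ot\id)\gamma(\rho^{1/2})$.
The column $\zeta=Y(\hq\ot1)$ lies in an off-diagonal corner of this algebra, and $\zeta^*\zeta=\Lambda_q(\rho)$.
By \eqref{eq:cov} and the action identity, $\id\ot\gamma$ sends $Y$ to $V(1\ot Y)V^*$.
Therefore
$$\tilde\gamma(\zeta)-1\ot\zeta=(1\ot Y)(V^*-1)(1\ot\hq\ot1).$$
Since $(\id\ot\Tr)(Y^*Y)=\Tr(\rho)1$, we get $\cE_\mu(\zeta)=\Tr(\rho)\cE_\mu(\hq)$.
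The four corners are mutually orthogonal and invariant, and $|\zeta+\zeta^*|=|\zeta^*|\oplus\xi$.
By Lemma \ref{lem:markov}(1), $\cE_\mu(\xi)\leq\cE_\mu(\zeta+\zeta^*)=2\cE_\mu(\zeta)$.

Proof of (2) and (3).
The Powers--St\o rmer inequality and the properties of $\gamma_*$ bound the left hand sides by $\|\gamma(u)\sigma^2\gamma(u)^*-\sigma^2\|_1$ and by $\|\gamma(a)\sigma^2\gamma(a)^*-(1\ot a)\sigma^2(1\ot a)^*\|_1$.
We conclude with the Cauchy--Schwarz inequality.
\end{proof}

\begin{lem}\label{lem:comm}
Let $\alpha$ be an action on a finite factor $(M,\tau)$, contained unitally in a semifinite algebra $P$.
Let $Q\subset M$ be a unital matrix algebra and let $u\in M$.
Put
$$z=\alpha(u)-(\id\ot E_Q)\alpha(u),\qquad h=(\omega_q\ot\id)(z^*z+zz^*)\in M.$$
If $\rho\in(Q'\cap P)_+$ has finite trace, then
$$\|[\alpha(u),\hq\ot\rho^{1/2}]\|_2\leq\Tr(\rho)^{1/2}\|[\alpha(u),\hq\ot1]\|_2+2\Tr(\rho h)^{1/2}.$$
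If $M$ is hyperfinite and $u,q$ are fixed, then $\tau(h)\to0$ as $Q$ increases to $M$.
\end{lem}

\begin{proof}
The product of $z$ and $\hq\ot\rho^{1/2}$, in either order, has norm at most $\Tr(\rho h)^{1/2}$.
Put $y=\alpha(u)-z$.
Since $P=Q\ot(Q'\cap P)$, the commutator of $y$ with $\hq\ot\rho^{1/2}$ has norm $\Tr(\rho)^{1/2}\|[y,\hq\ot1]\|_2$.
Now $[y,\hq\ot1]$ is the image of $[\alpha(u),\hq\ot1]$ under $\id\ot E_Q$.
The last assertion holds because $z\to0$ $*$-strongly.
\end{proof}

Averaging usually destroys orthogonality.
The next lemma uses the opposite algebra to prevent this, and it is the only place in this section where strict outerness enters.
For a matrix algebra $C$ with normalized trace $\tau_C$, we extend $\gamma$ and $\Lambda_q$ trivially to $P\ot C$.

\begin{lem}\label{lem:sep}
Suppose that $P$ is an injective factor of type II and that $\gamma$ is strictly outer.
Let $Q\subset P$ be a unital matrix algebra.
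Let $F\subset Q'\cap P$ be a copy of $M_2(\C)$ with finite unit $f=f^++f^-$, where $f^\pm$ are minimal projections of $F$.
Given $\ep>0$, there are a matrix algebra $C$ and a positive $c\in fPf\ot C$ commuting with $Q$ and $F$ such that
$$(\id\ot\tau_C)(f^\pm c)=f^\pm,\qquad(\Tr\ot\id)(f^\pm c)=\Tr(f^\pm)1,$$
and such that the elements $\xi^\pm=\Lambda_q(f^\pm c)^{1/2}$ satisfy $\langle\xi^+,\xi^-\rangle<\ep$.
\end{lem}

\begin{proof}
Write $fPf=Qf\ot F\ot N$.
By \cite{Co76}, the II$_1$ factor $N$ is generated by an increasing sequence of matrix algebras $N_k$.
Represent the algebraic tensor product of $P$ and $N^\op$ on $H\ot L^2(P)f$, letting $P$ act through $\gamma$ and $N^\op$ by right multiplication.
Call this representation $\Pi$.
By \eqref{eq:outer}, its commutant is generated by $A'\ot1$ and the right multiplications by $Qf\ot F$.
Hence left multiplication by $1\ot f^+$ belongs to its bicommutant.

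Let $(\eta_i)$ be an orthonormal basis of $qH$.
By Kaplansky's theorem, there are $k$ and $z\in P\ot N_k^\op$ with $0\leq z\leq1$ such that $\Pi(z)$ is as close as we wish to $1\ot f^+$ on the vectors $\eta_i\ot f^\pm$.
Put $C=N_k^\op$.
With matrix units $(e_{ij})_{i,j\leq d}$ of $N_k$, put $c=d\sum e_{ij}\ot e_{ji}^\op$.
This is a positive multiple of a projection, and it has the required marginals.
Moreover, $(\id\ot\tau_C)(c(1\ot y^\op))=y$ for $y\in N_k$.
So \eqref{eq:dual} gives
$$\langle z\xi^\pm,\xi^\pm\rangle=\frac1{\Tr(q)}\sum_i\langle\Pi(z)(\eta_i\ot f^\pm),\eta_i\ot f^\pm\rangle.$$
Thus $\|(1-z)\xi^+\|_2$ and $\|z\xi^-\|_2$ are as small as we wish.
Since $\|\xi^\pm\|_2^2=\Tr(f^\pm)$, the same is true of $\langle\xi^+,\xi^-\rangle$.
\end{proof}

\subsection{The asymptotic fixed point algebra}\label{sec:setting}

We now make the following assumptions.
The quantum group is doubly amenable.
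The action $\gamma$ is strictly outer and trace preserving, on an injective factor $P$ of type II.
Finally, $M\subset P$ is a unital invariant subfactor isomorphic to $\C$ or $R$, and $\alpha=\gamma|_M$ preserves its trace $\tau$.

Fix a faithful normal state $\mu$ on $A$ and a dense sequence $(u_j)_{j\geq1}$ of unitaries of $M$.
Put
$$\cD(x)=\cE_\mu(x)+\sum_j2^{-j}\|[u_j,x]\|_2^2.$$
This is twice the energy of a Markov map, and it obeys the Leibniz rule.
A finite projection $e\in P$ is \emph{balanced} if $\Tr(ex)=\Tr(e)\tau(x)$ for all $x\in M$.

Let $(e_n)$ be non-zero balanced projections, all of the same trace, with $\cD(e_n)\to0$.
In the rest of this section, limits in $n$ are taken along a free ultrafilter $\mathcal U$.
We define
$$\cF=\Big\{(x_n)\in\textstyle\prod_{\mathcal U}e_nPe_n:\cD(x_n)\to0\Big\}.$$
By the Leibniz rule, this is a von Neumann subalgebra of the ultraproduct.
Since the $e_n$ are balanced, its elements commute asymptotically with every element of $M$.

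\begin{lem}\label{lem:pair}
Let $p\leq r$ be projections of $\cF$ with $r\neq0$, represented by projections $p_n\leq r_n\leq e_n$.
There are $t>0$, matrix algebras $C_n$ and positive elements $\xi_n^\pm\in P\ot C_n$ with the following properties.
\begin{enumerate}
\item $(\id\ot\tau_{C_n})((\xi^\pm_n)^2)\leq1$ and $(\Tr\ot\id)((\xi_n^\pm)^2)=t1$.
\item $\cD(\xi_n^\pm)\to0$, $\|(1-r_n)\xi_n^\pm\|_2\to0$ and $\langle\xi_n^+,\xi_n^-\rangle\to0$.
\item If $0\neq p\neq r$, then $\|(1-2p_n)\xi_n^+(1-2p_n)-\xi_n^-\|_2\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $0<t<\Tr(r)/2$.
If $0\neq p\neq r$, take also $t<\Tr(p)$ and $t<\Tr(r-p)$.
By a diagonal argument, it suffices to make the limits in (2) and (3) arbitrarily small.

Fix $\ep>0$ and $m\geq1$.
By Lemma \ref{lem:folner}, we can choose $q$ with $\cE_\mu(\hq)<\ep$ and $\|[\alpha(u_j),\hq\ot1]\|_2<\ep$ for $j\leq m$.
Then choose a matrix algebra $Q\subset M$ such that the elements $h_j$ attached to $u_j$ in Lemma \ref{lem:comm} satisfy $\tau(h_j)<\ep^2$ for $j\leq m$.
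There are projections $p_n'\leq r_n'$ in $Q'\cap P$ with $\|p_n-p_n'\|_2+\|r_n-r_n'\|_2\to0$.

For $\mathcal U$-almost every $n$, pick a partial isometry $v_n\in Q'\cap P$ whose two supports are orthogonal, have trace $t$ and lie under $r_n'$.
If $0\neq p\neq r$, take one support under $p_n'$ and the other under $r_n'-p_n'$.
Apply Lemma \ref{lem:sep} to the algebra $F_n$ generated by $v_n$ and to
$$f_n^\pm=\tfrac12\big(v_n^*v_n+v_nv_n^*\pm(v_n+v_n^*)\big).$$
We obtain $\rho_n^\pm=f_n^\pm c_n$ and $\xi_n^\pm=\Lambda_q(\rho_n^\pm)^{1/2}$ with $\langle\xi_n^+,\xi_n^-\rangle<\ep$.
Property (1) follows from the marginals of $\rho_n^\pm$, since $\Lambda_q$ is a Markov map.

We have $\Tr(f_n^\pm h_j)\leq\Tr(r_n'h_j)\leq\Tr(e_n)\tau(h_j)+o(1)$.
So Lemma \ref{lem:root}(1), (2) and Lemma \ref{lem:comm} give $\lim\cD(\xi_n^\pm)=O(\ep+2^{-m})$, with a constant depending only on $t$ and $\Tr(e_n)$.

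Let $a_n$ be $1-r_n'$ or $1-2p_n'$.
The marginal of $\rho_n^\pm$ on $P$ is at most $1$.
Hence the right hand side in Lemma \ref{lem:root}(3) is at most $2t^{1/2}\|\gamma(a_n)-1\ot a_n\|_{\omega_q}$, which tends to $0$.
For $a_n=1-r_n'$ we have $a_n\rho_n^\pm a_n=0$, so $\|(1-r_n')\xi_n^\pm\|_2\to0$.
In the situation of (3), the element $a_n=1-2p_n'$ commutes with $c_n$ and exchanges $f_n^+$ and $f_n^-$.
The Powers--St\o rmer inequality then gives $\|a_n\xi_n^+a_n-\xi_n^-\|_2\to0$.
Finally, (1) implies $\|x\xi_n^\pm\|_2\leq\|x\|_2$ for $x\in P$, so we may replace $p_n',r_n'$ by $p_n,r_n$.
\end{proof}

\begin{lem}\label{lem:signs}
Let $L_n$ be uniformly bounded operators on $L^2(e_nPe_n)$ such that $L_nx_n\to0$ for every $(x_n)\in\cF$.
If $\xi_n$ is either of the sequences in Lemma \ref{lem:pair}, then $(L_n\ot1)(e_n\xi_ne_n)\to0$.
\end{lem}

\begin{proof}
Assume that $\|L_n\|\leq1$ and that the norms converge to $3\ep>0$.
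Write $\xi_n=\sum_i\xi_{n,i}\ot b_i$ in a self-adjoint orthonormal basis of $L^2(C_n)$.
The $\xi_{n,i}$ are self-adjoint and $\sum_i\xi_{n,i}^2\leq1$.
Put $x_n=\sum_i\pm\xi_{n,i}$ with independent uniform signs.
Then
$$\Ex\|L_n(e_nx_ne_n)\|_2^2\to9\ep^2,\qquad\Ex\cD(x_n)=\cD(\xi_n),\qquad\Ex\Tr(x_n^4)\leq3\Tr\Big(\big(\textstyle\sum_i\xi_{n,i}^2\big)^2\Big)\leq3t.$$
Let $h$ be the truncation at $\pm b$, where $3t/b^2\leq\ep^2$.
We have $\Ex\|x_n-h(x_n)\|_2^2\leq\ep^2$.
So $y_n=e_nh(x_n)e_n$ satisfies $\|y_n\|\leq b$ and $\lim\Ex\|L_ny_n\|_2^2\geq4\ep^2$.
By Lemma \ref{lem:markov}(1) and the Leibniz rule, $\Ex\cD(y_n)\to0$.

The random variables $\|L_ny_n\|_2$ are uniformly bounded.
Thus the event $\|L_ny_n\|_2\geq\ep$ has probability bounded below for $\mathcal U$-almost every $n$.
By Markov's inequality, we can choose signs in this event with $\cD(y_n)\to0$.
Then $(y_n)\in\cF$, a contradiction.
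\end{proof}

\begin{prop}\label{prop:factor}
The algebra $\cF$ is a II$_1$ factor.
\end{prop}

\begin{proof}
Suppose that $p\neq0,1$ is a central projection of $\cF$.
Apply Lemma \ref{lem:pair} with $r=1$, and Lemma \ref{lem:signs} with $L_n=[p_n,\,\cdot\,]$.
We get $[p_n,\xi_n^+]\to0$, and so $\xi_n^+-\xi_n^-\to0$ by Lemma \ref{lem:pair}(3).
This is absurd, because $\|\xi_n^+-\xi_n^-\|_2^2\to2t$.

Suppose that $r$ is a minimal projection of $\cF$.
Apply the two lemmas with $p=0$ and $L_n(x)=r_nxr_n-\Tr(r_nx)r_n/\Tr(r_n)$.
We get positive elements $a_n^\pm\in C_n$ with $\xi_n^\pm-r_n\ot a_n^\pm\to0$.
Squaring and applying $\Tr\ot\id$ gives $\|t1-\Tr(r_n)(a_n^\pm)^2\|_1\to0$.
By the Powers--St\o rmer inequality, $a_n^+-a_n^-\to0$.
Again $\xi_n^+-\xi_n^-\to0$, which is absurd.
\end{proof}

\section{Cocycle embeddings}

\subsection{From almost invariant projections to cocycles}

We keep the assumptions on $\gamma$, $P$ and $M$ from Section \ref{sec:setting}.

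\begin{prop}\label{prop:exact}
Suppose that there are balanced projections $p_n\in P$ of trace $1$ with $\cD(p_n)\to0$.
Let $p\in P$ be any projection of trace $1$.
Then there are a unital normal embedding $\phi:M\to pPp$ and a partial isometry $w\in A\ot P$ that satisfy \eqref{eq:cocycle}, \eqref{eq:morphism}, $ww^*=1\ot p$ and $w^*w=\gamma(p)$.
\end{prop}

\begin{proof}
Let $\ep>0$.
We claim that for all large $k,l$ there is a partial isometry $v$ from $p_k$ onto $p_l$ with $\cD(v)<\ep$.
Otherwise, take bad pairs $(k_n,l_n)$ tending to infinity, and apply Proposition \ref{prop:factor} to $M_2(P)$ with $e_n=p_{k_n}\oplus p_{l_n}$.
The two summands define projections of $\cF$ with equal trace, so they are equivalent in $\cF$.
Lifting this equivalence gives a contradiction.

Pass to a subsequence and put $p_0=p$.
We obtain partial isometries $v_n$ from $p_n$ onto $p_{n+1}$ with $\cD(v_n)\leq4^{-n}$ for $n\geq1$.
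Put
$$V_n=v_{n-1}\cdots v_0,\qquad\phi_n(x)=V_n^*xV_n,\qquad w_n=(1\ot V_n^*)\gamma(V_n).$$
Each $\phi_n:M\to pPp$ is unital, completely positive and trace preserving.
We have $\|\phi_{n+1}(u_j)-\phi_n(u_j)\|_2\leq\|[u_j,v_n]\|_2$, so $\phi_n$ converges pointwise in $\|\cdot\|_2$ to a map $\phi$.
Each $\phi(u_j)$ is a unitary, because $[u_j,p_n]\to0$.
Hence $\phi$ is a trace preserving homomorphism.

Next,
$$w_{n+1}^*-w_n^*=\gamma(V_n^*)\big(\gamma(v_n^*)-1\ot v_n^*\big)(1\ot V_{n+1}),$$
so $\|w_{n+1}^*-w_n^*\|_\mu\leq2^{-n}$.
Therefore $w_n^*$ converges strongly to an element $w^*$.
Since $\|\gamma(p_n)-1\ot p_n\|_\mu\to0$, we have $ww^*=1\ot p$.
Also $w^*w\leq\gamma(p)$.
For the same reason,
$$(\id\ot\gamma)(w_n^*)(w_n^*)_{23}-(\Delta\ot\id)(w_n^*)=(\id\ot\gamma)\gamma(V_n^*)\,\big(\gamma(p_n)-1\ot p_n\big)_{23}(1\ot1\ot V_n)$$
tends to $0$ in $\|\cdot\|_{\mu\ot\mu}$.
This proves \eqref{eq:cocycle}.

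For $x\in M$ we have
\begin{align*}
\gamma(\phi_n(x))w_n^*&=\gamma(V_n^*)\alpha(x)\gamma(p_n)(1\ot V_n),\\
w_n^*(\id\ot\phi_n)\alpha(x)&=\gamma(V_n^*)(1\ot p_n)\alpha(x)(1\ot V_n).
\end{align*}
Approximate $\alpha(x)$ in the norm of $\mu\ot\tau$ by sums of elementary tensors, and use that $p_n$ is balanced.
We get $\|(1\ot(1-p_n))\alpha(x)(1\ot p_n)\|_\mu\to0$, and $(\id\ot\phi_n)\alpha(x)\to(\id\ot\phi)\alpha(x)$ strongly.
Hence $\gamma(\phi(x))w^*=w^*(\id\ot\phi)\alpha(x)$, which gives \eqref{eq:morphism}.

Finally, let $U$ implement $\gamma$.
The operator $Uw^*$ is an isometry of $H\ot pL^2(P)$, and by \eqref{eq:cocycle} it satisfies the corepresentation identity.
So it is unitary, which means that $w^*w=\gamma(p)$.
\end{proof}

\begin{prop}\label{prop:embed}
Let $\G$ be doubly amenable, and let $\alpha,\beta$ be strictly outer actions on hyperfinite II$_1$ factors $M,N$.
Then there is a cocycle embedding of $(M,\alpha)$ in $(N,\beta)$.
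\end{prop}

\begin{proof}
Give $P=B(H)\ot B(L^2M)\ot N$ the action $\gamma=\Ad W^*\circ(\id\ot\beta)$, where the second leg of $W$ lies in $B(H)$.
It is strictly outer and trace preserving, and $x\mapsto\alpha(x)\ot1$ embeds $M$ equivariantly in $P$.

Consider a projection $q\ot r\ot e$, chosen in the following order.
First, $q$ is far out in a F\o lner sequence.
Then $r$ is the projection onto $L^2(Q)$ for a large matrix algebra $Q\subset M$.
It commutes with $Q$, and $\Tr(rx)=\dim(Q)\tau(x)$ for $x\in M$.
Last, $e\in N$ has trace $1/(\Tr(q)\dim Q)$ and is far out in an almost invariant sequence of projections of this trace.
Such a sequence exists by Proposition \ref{prop:factor}, applied to $\C\subset N$.

The projection $q\ot r\ot e$ is balanced and has trace $1$.
By Lemmas \ref{lem:folner}(1) and \ref{lem:comm}, it almost commutes with any given finite set of unitaries of $M$.
Its image under $\gamma$ differs from it by the sum of $(\delta(q)-1\ot q)\ot r\ot e$ and $\Ad W^*(q\ot r\ot(\beta(e)-1\ot e))$.
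The first term has $\|\cdot\|_\mu$-norm $\cE_\mu(\hq)^{1/2}$, and the second is small by the choice of $e$.

We can thus apply Proposition \ref{prop:exact} with $p=p'\ot1$, where $p'$ has rank one, so that $pPp=N$.
The element $wW^*$ is a unitary of $A\ot pPp$ and a $\beta$-cocycle.
The pair $(\phi,wW^*)$ is the required embedding.
\end{proof}

\subsection{Proof of Theorem \ref{theo:A}: uniqueness}

Let $\alpha,\beta$ be strictly outer actions on hyperfinite II$_1$ factors $M,N$.
By Proposition \ref{prop:embed}, after perturbing $\beta$ we may assume that $M\subset N$ and $\beta|_M=\alpha$.
The same proposition gives a cocycle embedding $(\psi,w)$ of $(N,\beta)$ in $(M,\alpha)$.

The action $\gamma=\Ad(1\oplus w)\circ(\id\ot\beta)$ on $M_2(N)$ is strictly outer, and $y\mapsto y\oplus\psi(y)$ embeds $N$ equivariantly.
Apply Proposition \ref{prop:factor} with $e_n=1$.
The matrix units $e_{11},e_{22}$ belong to $\cF$, so they are equivalent in $\cF$.
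This gives unitaries $a_n\in N$ such that $a_ne_{12}$ is almost invariant and $a_n\psi(y)a_n^*\to y$ for $y\in N$.
The same argument in $M_2(M)$, with the embedding $x\mapsto x\oplus\psi(x)$ of $M$, gives unitaries $b_n\in M$ such that $b_ne_{12}$ is almost invariant and $b_n\psi(x)b_n^*\to x$ for $x\in M$.

Put $u_n=a_nb_n^*$.
By the Leibniz rule, $u_ne_{11}=(a_ne_{12})(b_ne_{12})^*$ is almost invariant.
Hence
\begin{itemize}
\item $(1\ot u_n)\beta(u_n^*)\to1$ $*$-strongly;
\item $\|[u_n,x]\|_2\to0$ for $x\in M$;
\item $\|u_n^*yu_n-b_n\psi(y)b_n^*\|_2\to0$ for $y\in N$, where $b_n\psi(y)b_n^*\in M$.
\end{itemize}

Take dense sequences $(x_j)$ and $(y_j)$ in the unit balls of $M$ and $N$.
Define unitaries $U_0=1$ and $U_{k+1}=U_ku_{n(k)}$, choosing $n(k)$ so large that three conditions hold.
First, the cocycles $w_k=(1\ot U_k)\beta(U_k^*)$ and $w_{k+1}$ are within $2^{-k}$ for a fixed metric of the $*$-strong topology.
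Second, for $j\leq k$ there is $x_{j,k}\in M$ with $\|U_{k+1}^*y_jU_{k+1}-x_{j,k}\|_2<2^{-k}$.
Third, $\|[u_{n(k)},x]\|_2<2^{-k}$ when $x$ is one of $x_1,\dots,x_k$ or one of the $x_{j,l}$ with $l<k$.
We take the metric to be complete on the unitary group.

Then $\theta(x)=\lim U_kxU_k^*$ is a trace preserving homomorphism from $M$ to $N$.
It is onto, since $\|\theta(x_{j,k})-y_j\|_2\leq2^{1-k}$.
The $w_k$ converge to a $\beta$-cocycle $w_\infty$.
Letting $k\to\infty$ in
$$w_k\beta(U_kxU_k^*)w_k^*=(\id\ot\Ad U_k)\alpha(x)$$
shows that $(\theta,w_\infty)$ is a cocycle conjugacy.\qed

\subsection{Proof of Theorem \ref{theo:A}: existence}

Put $K_n=H^{\ot n}$, and let $X_n=W_{0n}\cdots W_{01}\in A\ot B(K_n)$.
This is a corepresentation.
The action $\delta_n=\Ad X_n^*$ on $B(K_n)$ preserves the trace, and $\delta_{n+1}$ extends $\delta_n$.

We will choose $q_1,q_2,\dots$ successively from a F\o lner sequence.
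Let $D$ be the infinite tensor product of the $(B(H),\omega_{q_n})$, acting on $\bigotimes_n(\HS(H),\hq_n)$.
It is a semifinite injective factor, and this Hilbert space is $L^2(D)$.
We view $\HS(K_n)$ inside $L^2(D)$ through $y\mapsto y\ot q_{n+1}\ot q_{n+2}\ot\cdots$, rescaling its norm accordingly.
Let $U_n$ be the unitary on $H\ot\HS(K_n)$ that implements $\delta_n$.
We have
$$\delta_{n+1}(y\ot q)-\delta_n(y)\ot q=X_n^*\big(\delta(q)-1\ot q\big)_{0,n+1}(1\ot y)X_n.$$
So for a fixed $\zeta\in H\ot\HS(K_n)$, the norm of $U_{n+1}^*\zeta-U_n^*\zeta$ tends to $0$ as $q_{n+1}$ runs through the F\o lner sequence.

Write $\omega_n$ for $\omega_{q_n}$, and fix a dense sequence $(\nu_j)$ of normal states on $\hat A$.
Using also Lemma \ref{lem:folner}(2), we choose $q_{n+1}$ such that
\begin{enumerate}
\item[(a)] $\|U_{n+1}^*\zeta-U_n^*\zeta\|<2^{-n}$ for $\zeta$ in a finite set $Z_n\subset H\ot\HS(K_n)$, where the sets $Z_n$ increase and have dense union;
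\item[(b)] $\|\nu*\omega_{n+1}-\omega_{n+1}\|<2^{-n}$ for $\nu=\nu_1,\dots,\nu_n$ and for $\nu=\omega_{m+1}*\cdots*\omega_n$ with $m<n$.
\end{enumerate}

\emph{The action on $D$.}
By (a), the $U_n^*$ converge strongly to an isometry $U^*$.
The operator $U$ satisfies the corepresentation identity, so it is unitary.
The normal homomorphism $\gamma(x)=U^*(1\ot x)U$ extends every $\delta_n$, and is therefore an action on $D$.

Let $y,z\in D$ come from $\HS(K_m)$, with $z$ a projection.
For $n\geq m$, let $y_n\in B(K_n)$ be the product of the first $n$ legs of $y$.
Then $y_n\to y$ strongly, and $\gamma(y_n)(\eta\ot z)=[U_n^*(\eta\ot y)]z$.
In the limit, $\gamma(y)(\eta\ot z)=[U^*(\eta\ot y)]z$.
This extends to all $y\in D\cap L^2(D)$ by bounded approximation.
Letting $z$ increase to $1$ gives $\|\gamma(y)(\eta\ot1)\|=\|\eta\|\|y\|_2$.
Thus $\gamma$ preserves the trace.

\emph{Strict outerness.}
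Let $y\in B(H)\ot D$ be a contraction commuting with $\gamma(D)$.
Let $y_n\in B(H)\ot B(K_n)$ be its slice by the state $\bigotimes_{k>n}\omega_k$.
Then $y_n\to y$ weakly.
Since $y_n$ commutes with $\delta_n(B(K_n))$, we have $y_n=X_n^*(c_n\ot1)X_n$ for a contraction $c_n\in B(H)$.

Put $\Theta_\nu(c)=(\id\ot\nu)(W^*(c\ot1)W)$.
Then $\Theta_\nu\Theta_{\nu'}=\Theta_{\nu*\nu'}$ and $c_n=\Theta_{\omega_{n+1}}(c_{n+1})$.
So $\|\Theta_\nu(c_n)-c_n\|\leq2^{-n}$ for every $\nu$ listed in (b).
Taking $\nu=\omega_{m+1}*\cdots*\omega_n$ gives $\|c_m-c_n\|\leq2^{-n}$ for $m<n$.
Hence the sequence $(c_n)$ has a constant value $c$, and $\Theta_{\nu_j}(c)=c$ for all $j$.
It follows that $c\ot1$ commutes with $W$, so that $c\in A'$ and $y=c\ot1$.
This proves \eqref{eq:outer}.

\emph{Passing to a finite corner.}
By Lemmas \ref{lem:root}(1) and \ref{lem:markov}(2), there are non-zero finite projections $r_n\in D$ with $\cE_\mu(r_n)/\Tr(r_n)\to0$.
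Extend $\gamma$ trivially to the injective II$_\infty$ factor $P=D\ot R\ot B(\ell^2)$.
Tensor $r_n$ with a projection of $R\ot B(\ell^2)$ of trace $1/\Tr(r_n)$.
We obtain an almost invariant sequence of projections of trace $1$.

Proposition \ref{prop:exact} with $M=\C$ now gives $p$ and $w$ such that $x\mapsto w\gamma(x)w^*$ is an action on $pPp\cong R$.
By \eqref{eq:outer}, the commutant of its image in $B(H)\ot pPp$ is $w(A'\ot1)w^*=A'\ot p$.
So this action is strictly outer.\qed

\section{Examples}

\subsection{Amenable groups and their duals}

Let $G$ be an amenable locally compact second countable group, and let $A=L^\infty(G)$.
View Hilbert--Schmidt operators as kernels $k(s,t)$.
Then $\delta(k)$ is the function $g\mapsto k(gs,gt)$, and $\hat\delta(k)$ is the operator valued kernel $k(s,t)\lambda_{st^{-1}}$.

Take $k(s,t)=f(s)\varphi(s^{-1}t)$, where $f,\varphi\in C_c(G)$ are unit vectors of $L^2(G)$.
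Choose first $f$ almost invariant under left translations.
Then choose the support of $\varphi$ so small that $st^{-1}$ is close to the identity on the support of $k$.
This shows that $G$, and hence its dual, is doubly amenable.

\subsection{Discrete and compact Kac algebras}

If $\G$ is an amenable discrete Kac algebra, it has F\o lner sets of irreducible representations, see \cite{Ky08}.
The corresponding central projections $q\in A$ have finite rank, and the vectors $\hq$ are almost invariant for $\delta$.
They are fixed by $\hat\delta$, since they lie in $A'$.
So Theorem \ref{theo:A} contains the uniqueness theorems of \cite{Oc85,MT07} for $R$.

\subsection{Bicrossed products and the proof of Theorem \ref{theo:B}}

Write each $x\in G$ as $x=p_1(x)p_2(x)$ with $p_i(x)\in G_i$.
The bicrossed product $\G$ acts on $H=\ell^2(G)$, and its multiplicative unitary is $W\xi=\xi\circ v$, where
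$$v(x,y)=\big(x\,p_1(p_2(x)^{-1}y),\ p_2(x)^{-1}y\big),$$
see \cite{BSV03}.
For $t\in G_2$ and $k\in G_1$, let $e_t$ be the indicator function of $G_1t$ and put $(\rho_k\xi)(x)=\xi(xk)$.
The operators $\theta_{t,k}=e_t\rho_k$ generate $A$, and
$$\Delta(\theta_{t,k})=\sum_{s,r\in G_2,\ sr=t}\theta_{s,p_1(rk)}\ot\theta_{r,k}.$$

\emph{Amenability.}
On $G\times G_2$ we have $v(x,y)=(x,p_2(x)^{-1}y)$, and on $G_1\times G$ we have $v(x,y)=(xp_1(y),y)$.
So F\o lner sets of $G_2$ and $G_1$ give almost invariant vectors for $W$ and $\hat W$.
By \cite{BT03}, both $\G$ and $\hat\G$ are coamenable and amenable.

\emph{A family of actions.}
We use the construction of \cite{Va05}, which is easily checked in this discrete case.
Let $\sigma$ be an outer action of $G$ on $R$.
The crossed product $N=R\rtimes G_1$ is a hyperfinite II$_1$ factor.
Denote its canonical unitaries by $u_k$, and put $k_t=p_1(t^{-1}k)$.
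Define
$$\alpha(x)=\sum_{t\in G_2}e_t\ot\sigma_t^{-1}(x),\qquad\alpha(u_k)=\sum_{t\in G_2}\theta_{t,k_t}\ot u_{k_t}\qquad(x\in R,\ k\in G_1).$$
We have $tk_t=kt'$ with $t'=p_2(tk_t)$, and $\theta_{t,k_t}=\theta_{t,k_t}e_{t'}$.
It follows that $k\mapsto\alpha(u_k)$ is a unitary representation and that $\alpha(u_k)\alpha(x)=\alpha(\sigma_k(x))\alpha(u_k)$.
Also $(\id\ot\tau)\alpha(xu_k)=\tau(xu_k)1$, so $\alpha$ extends normally to $N$.
The formula for $\Delta$ shows that it is an action.

Let $y\in B(H)\ot N$ commute with $\alpha(N)$.
The $k$-th Fourier coefficient of $e_sye_t$ intertwines $\sigma_s^{-1}$ and $\sigma_k\sigma_t^{-1}$.
Since $\sigma$ is outer and $G_1\cap G_2$ is trivial, it vanishes unless $k=1$ and $s=t$, in which case it lies in $B(H)\ot1$.
So $y=c\ot1$, where $c$ commutes with every $e_t$.
Commutation with the $\alpha(u_k)$ then gives $c\in A'$.
Thus $\alpha$ is strictly outer.
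In particular, the scaling group of $\G$ is trivial.

\emph{If $G$ is amenable, then $\G$ is doubly amenable.}
Let $g_2(x)$ be the unique element of $G_2\cap xG_1$, and put $\kappa(x)=p_1(x)^{-1}g_2(x)$.
This is a bijection of $G$.
For a finite set $\Phi\subset G$, let $q$ be the indicator function of $\kappa^{-1}(\Phi)$.

Let $s=p_2(x)$ and $h=p_1(y)$, and write $sh^{-1}=h's'$ with $h'\in G_1$, $s'\in G_2$.
The second coordinate of $v^{-1}(x,y)$ is $s'y$, and $\kappa(s'y)=h's'g_2(y)=s\kappa(y)$.
The first coordinate $x'$ of $v(x,y)$ satisfies $p_1(x')=p_1(x)h$ and $g_2(x')=g_2(x)$, so $\kappa(x')=h^{-1}\kappa(x)$.
Therefore $W^*(1\ot q)W$ and $W(q\ot1)W^*$ are the indicator functions of
$$\{(x,y):p_2(x)\kappa(y)\in\Phi\}\quad\text{and}\quad\{(x,y):p_1(y)^{-1}\kappa(x)\in\Phi\}.$$
So left F\o lner sets of $G$ give a F\o lner sequence.
By Theorem \ref{theo:A}, double amenability in turn implies uniqueness.

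\emph{If $G$ is not amenable, then uniqueness fails.}
We adapt the argument of \cite{Jo83}.
Consider bounded central sequences $(z_n)$ in $N$ that are almost invariant.
Cocycle perturbations do not change this set of sequences, because $1\ot z_n$ commutes asymptotically with every element of $A\ot N$.

Let $\sigma$ be the Bernoulli shift on $R=\bigotimes_GM_2(\C)$, and let $(z_n)$ be such a sequence for the associated action $\alpha$.
If $\mu$ is the vector state of the point $t\in G_2$, then $T_\mu=\sigma_t^{-1}\circ E_R$.
Hence $z_n-E_R(z_n)\to0$, and $E_R(z_n)$ is almost invariant under $G_2$.
By centrality it is also almost invariant under $G_1$, and so under $G$.
The representation of $G$ on $L^2(R)\ominus\C$ is contained in a multiple of the regular one.
Since $G$ is not amenable, $\|z_n-\tau(z_n)\|_2\to0$.

The strictly outer action $\alpha\ot\id$ on $N\ot R$ has non-trivial invariant central sequences.
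So it is not cocycle conjugate to $\alpha$.

\emph{An example.}
Let $G=\mathrm{PGL}_2(\mathbb Q)$, which is not amenable.
Let $G_1$ be the image of the upper triangular matrices, and let $G_2$ be the image of the non-zero matrices $\left(\begin{smallmatrix}a&-b\\b&a\end{smallmatrix}\right)$.
The first group is solvable and is the stabilizer of a point of $\mathbb P^1(\mathbb Q)$.
The second is abelian and acts simply transitively on $\mathbb P^1(\mathbb Q)$.
Hence $G=G_1G_2$ and $G_1\cap G_2$ is trivial.\qed

\end{document}
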